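\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\V}{\mathcal{V}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Global uniqueness of conformally compact Einstein metrics]{On Global Uniqueness of Conformally Compact Einstein Metrics with Berger Conformal Infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we prove that for a Berger metric $\hat g=\lambda_1\sigma_1^2+\lambda_2(\sigma_2^2+\sigma_3^2)$ on $S^3$ with $\frac12\le\lambda_1/\lambda_2\le4$, Pedersen's metric is the only conformally compact Einstein metric on the $4$-ball with conformal infinity $[\hat g]$. No curvature or symmetry condition is imposed on the filling. The proof uses a harmonic map to bound the renormalized volume sharply from below. It also shows that every self-dual conformally compact Einstein metric on the ball with sectional curvature at most $-\frac12$ and non-negative Yamabe constant at infinity is globally unique. Among non-positively curved metrics, we obtain uniqueness for all left invariant conformal infinities.
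\end{abstract}

\maketitle

\section{Introduction}

A basic question about conformally compact Einstein metrics (see Definition \ref{def:cce}) is whether they are determined by their conformal infinity. In this paper we study it on the $4$-ball $B^4$, for conformal infinities which need not be close to the round sphere.

The round sphere bounds only the hyperbolic space \cite{AD,Q,DJ,LQS}. Nearby conformal classes were filled in by Graham and Lee \cite{GL}. Chang, Ge and Qing \cite{CGQ} (see also \cite{CGJQ}) showed by a compactness argument that these fillings are globally unique in a small neighborhood of the round class. Recent work of Loren \cite{Lo} and of Mazurowski, Wang, Yao and Zhou \cite{MWYZ} treats existence on $B^4$ for classes of positive Yamabe constant. Explicit self-dual fillings are known for the Berger metrics, by Pedersen \cite{Pe}, and for the left invariant metrics on $S^3=\mathrm{SU}(2)$, by Hitchin \cite{Hi1}. G.~Li \cite{Li1} proved that for $\frac14<\lambda_1/\lambda_2<4$ a \emph{non-positively curved} filling of a Berger sphere must be Pedersen's metric. In \cite{Li2} he extended this to left invariant metrics near the round one. In both papers the curvature hypothesis is removed, by means of \cite{LQS}, only in an unspecified neighborhood of the round sphere.

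Our main theorem removes this hypothesis in the whole range where the theorem of \cite{Li1} is not vacuous. We write $\V$ for the renormalized volume, $\chi$ for the Euler characteristic and $\tau$ for the signature. We orient $S^3$ so that Pedersen's metric has $W^-=0$, and we orient its fillings accordingly.

\begin{thm}\label{thm:main}
Let
\[
\hat g=\lambda_1\sigma_1^2+\lambda_2(\sigma_2^2+\sigma_3^2)
\]
be a Berger metric on $S^3$, and assume that $t=\lambda_1/\lambda_2$ satisfies $\frac12\le t\le4$. Then, up to isometry, Pedersen's metric is the only conformally compact Einstein metric on $B^4$ with conformal infinity $(S^3,[\hat g])$. More generally, every oriented conformally compact Einstein manifold $(M^4,g)$ with this conformal infinity satisfies
\[
\V(g)\ge\frac{4\pi^2}{3}\,t(2-t),\qquad 2\chi(M)-3\tau(M)\ge2,
\]
and equality in either inequality holds only for Pedersen's metric.
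\end{thm}

The two endpoints have a geometric meaning. The scalar curvature of $\hat g$ is non-negative exactly when $t\le4$, and Pedersen's metric is non-positively curved exactly when $t\ge\frac12$. For $t\ge\frac23$ the theorem is a special case of a result in which no symmetry appears.

\begin{thm}\label{thm:general}
Let $g_0$ be a conformally compact Einstein metric on $B^4$ with sectional curvature $K\le-\frac12$, whose conformal infinity has non-negative Yamabe constant. Then every oriented conformally compact Einstein manifold $(M^4,g)$ with the same conformal infinity satisfies $\V(g)\ge\V(g_0)$, with equality only if $g$ is isometric to $g_0$. If moreover $g_0$ is self-dual, then up to isometry it is the only conformally compact Einstein metric on $B^4$ with this conformal infinity.
\end{thm}

In particular, a conformal class on $S^3$ with non-negative Yamabe constant has at most one filling on $B^4$ with $K\le-\frac12$. If we keep the curvature hypothesis of \cite{Li1,Li2}, then we can drop all restrictions on the parameters.

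\begin{thm}\label{thm:npc}
Let $\hat g$ be any left invariant metric on $S^3$. Up to isometry there is at most one non-positively curved conformally compact Einstein metric on $B^4$ with conformal infinity $[\hat g]$, and it is self-dual for one of the two orientations. For a Berger metric it exists if and only if $\lambda_1/\lambda_2\ge\frac12$.
\end{thm}

We do not settle uniqueness on the ball without a curvature hypothesis for $t<\frac12$ or $t>4$. Nor do we exclude fillings with $2\chi-3\tau>2$. For small $t$ such fillings exist, namely the Taub-bolt metrics \cite{HHP}.

Our strategy is the one used by Besson, Courtois and Gallot \cite{BCG} and by LeBrun \cite{LeB2} on closed real and complex hyperbolic $4$-manifolds. The Gauss--Bonnet and signature formulas show that a self-dual filling has the largest volume, as observed in the present setting by Hitchin \cite{Hi2} and Anderson \cite{An}. So it suffices to show that it also has the smallest volume. This is the new step, and it has to be carried out for a model which is not locally symmetric.

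In Section \ref{sec:harm} we construct a harmonic map $f$ from an arbitrary filling to the model, and we write the difference of the renormalized volumes as the integral of $|\nabla df|^2$ plus an algebraic expression in $df$. This expression can be negative. In Section \ref{sec:half} we absorb its negative part by applying the linear isoperimetric inequality, which comes from Lee's eigenfunction \cite{Lee}, to a suitable function of the singular values of $df$. Lee's estimate and a refined Kato inequality were combined earlier by X.~Wang \cite{Wa} to prove a vanishing theorem for harmonic $1$-forms. To reach $t=\frac12$ we need an isoperimetric inequality with a remainder term, which is proved in Section \ref{sec:iso}. Section \ref{sec:npc} contains the proof of Theorem \ref{thm:npc}, and Section \ref{sec:final} completes the proof of Theorem \ref{thm:main}.

\section{Conformally Compact Einstein Four-Manifolds}

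\begin{defn}\label{def:cce}
Let $M$ be the interior of a compact connected $4$-manifold $\overline M$ with boundary. A metric $g$ on $M$ is conformally compact Einstein if $\mathrm{Ric}_g=-3g$ and, for a defining function $x$ of $\partial M$, the metric $x^2g$ extends to a $C^2$ metric on $\overline M$. The conformal class $[\hat g]$ of its restriction to $\partial M$ is the conformal infinity. We always assume that $\hat g$ is smooth, and we call $(M,g)$ a filling of $[\hat g]$.
\end{defn}

By \cite{CDLS,Gr}, each representative $\hat g$ determines a collar of $\partial M$ in which
\begin{equation}\label{eq:FG}
g=x^{-2}(dx^2+h_x),\qquad h_x=\hat g+x^2g^{(2)}+x^3g^{(3)}+O(x^4),
\end{equation}
and $h_x$ is smooth up to $x=0$. Here $-g^{(2)}$ is the Schouten tensor of $\hat g$, so that $\tr g^{(2)}=-R_{\hat g}/4$, and $g^{(3)}$ is trace-free. The renormalized volume is defined by
\[
\mathrm{Vol}\{x\ge\varepsilon\}=c_0\varepsilon^{-3}+c_2\varepsilon^{-1}+\V(g)+o(1).
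\]
The constants $c_0,c_2$ depend only on $\hat g$, while $\V(g)$ does not depend on the choice of $\hat g$.

Suppose that $R_{\hat g}\ge0$. Lee \cite{Lee} proved that there is a function $U>0$ on $M$ with $U-x^{-1}$ bounded and
\begin{equation}\label{eq:Lee}
\Delta U=4U,\qquad|\nabla U|\le U.
\end{equation}
The following consequence is well known.

\begin{lem}\label{lem:cheeger}
Assume that $R_{\hat g}\ge0$. If $\zeta\ge0$ is Lipschitz and $\zeta+|\nabla\zeta|=O(x^6)$, then $\int_M|\nabla\zeta|\ge3\int_M\zeta$. The inequality is strict unless $\zeta\equiv0$.
\end{lem}

\begin{proof}
The Bochner formula gives $\Delta(U^2-|\nabla U|^2)=-2|\nabla^2U-Ug|^2$. The function $U^2-|\nabla U|^2$ is non-negative, and it is positive at a minimum point of $U$. Hence it is positive everywhere, and $\Delta\log U=4-|\nabla\log U|^2>3$. Now multiply by $\zeta$ and integrate by parts.
\end{proof}

We regard $W^\pm$ as endomorphisms of $\Lambda^\pm$. Anderson's formula \cite{An} reads
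\begin{equation}\label{eq:GB}
8\pi^2\chi(M)=\int_M\big(|W^+|^2+|W^-|^2\big)+6\V(g).
\end{equation}
By the signature formula \cite{Hi2,An}, the number $\int_M(|W^+|^2-|W^-|^2)-12\pi^2\tau(M)$ depends only on the oriented conformal infinity. Therefore, if $g_0$ is a filling on $B^4$ with $W^-=0$, then any filling $(M,g)$ of the same oriented conformal infinity satisfies
\begin{equation}\label{eq:top}
2\pi^2\big(2\chi(M)-3\tau(M)-2\big)=\int_M|W_g^-|^2+3\big(\V(g)-\V(g_0)\big).
\end{equation}

Normalize the left invariant forms so that $\sum\sigma_i^2$ is the unit round metric, and put $\hat g_t=t\sigma_1^2+\sigma_2^2+\sigma_3^2$. Its scalar curvature is $8-2t$. Pedersen's filling of $[\hat g_t]$, also known as the Taub-NUT-AdS metric \cite{Pe,HHP}, is
\[
g^P_t=\frac{t\,dz^2}{F}+4tF\sigma_1^2+4tz(z-1)(\sigma_2^2+\sigma_3^2),\qquad F=\frac{z-1}{z}\big(1+t(z^2-1)\big),
\]
where $z\ge1$ and $z=1$ is the center of the ball. It has $W^-=0$. The plane dual to $dz\wedge\sigma_1$ has curvature $-F''/2t=-1+w$, where
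\[
w=\frac{1-t}{t}\,z^{-3}.
\]
By the $\mathrm{U}(2)$ symmetry, the eigenvalues of $W^+$ are then $2w,-w,-w$. So the sectional curvature of a plane is
\begin{equation}\label{eq:PK}
K=-1-\tfrac12w+\tfrac32wn^2,
\end{equation}
where $n$ is the component of its normalized self-dual part along the eigenvector for $2w$. It follows that $K\le0$ everywhere if and only if $t\ge\frac12$, and that $K\le-\frac12$ if $t\ge\frac23$. Finally,
\begin{equation}\label{eq:Pvol}
\mathrm{Vol}\{z\le1+\xi\}=16\pi^2t^2N(\xi),\qquad N(\xi)=\tfrac12\xi^2+\tfrac13\xi^3.
\end{equation}
Hence $\int|W^+|^2=6\int w^2=8\pi^2(1-t)^2$, and \eqref{eq:GB} gives $\V(g_t^P)=\frac{4\pi^2}3t(2-t)$.

\section{A Harmonic Map Between Two Fillings}\label{sec:harm}

In this section $g_0$ is a non-positively curved conformally compact Einstein metric on $M_0=B^4$, whose conformal infinity has a representative $\hat g$ with $R_{\hat g}\ge0$. The manifold $(M,g)$ is any oriented filling of $[\hat g]$. We identify the collars of $M$ and $M_0$ by \eqref{eq:FG}. Since $M_0$ is contractible, this identification extends to a smooth map $f_0:M\to M_0$. Estimates for tensors refer to the norm of $g$, and they also hold for covariant derivatives.

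\begin{lem}\label{lem:exist}
There is a harmonic map $f:(M,g)\to(M_0,g_0)$ such that near infinity $f=\exp_{f_0}X$ with $X=O(x^{7/2})$. Consequently $f^*g_0-g=O(x^3)$ and $\tr_g(f^*g_0-g)=O(x^{7/2})$.
\end{lem}

\begin{proof}
By \eqref{eq:FG},
\[
h:=f_0^*g_0-g=x\,(g_0^{(3)}-g^{(3)})+O(x^4)=O(x^3).
\]
The leading term is tangential and trace-free, so $\tr h$ and $\operatorname{div}h$ are $O(x^4)$. Hence the tension field $\tr\nabla df_0$ is $O(x^4)$.

Exhaust $M$ by smooth compact domains $M_j$. By \cite{Ha} there are harmonic maps $f_j:M_j\to M_0$ equal to $f_0$ on $\partial M_j$. Since $M_0$ is a Hadamard manifold, $\Delta\, d(f_j,f_0)\ge-|\tr\nabla df_0|$ in the weak sense \cite{SY,DW}. By \eqref{eq:Lee}, $\Delta U^{-2}\le-2U^{-2}$. The maximum principle gives $d(f_j,f_0)\le CU^{-2}$ with $C$ independent of $j$. By Cheng's gradient estimate \cite{Ch} and Schauder estimates on unit balls, a subsequence converges to a harmonic map $f=\exp_{f_0}X$ with $X=O(x^2)$.

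Now expand the harmonic map equation at $f_0$. The linear term is $\Delta X+\mathrm{Ric}(X)$, up to an error $O(x^5)$. The constant term and the quadratic terms are $O(x^4)$. Thus
\[
\Delta X-3X=O(x^4),
\]
and $\Delta|X|\ge3|X|-Cx^4$ weakly. Near infinity we have $(3-\Delta)x^{7/2}=(\frac54+O(x^2))x^{7/2}$. So the maximum principle gives $|X|\le Cx^{7/2}$, and Schauder estimates give the same bound for the derivatives. Finally $f^*g_0-g=h+O(x^{7/2})$.
\end{proof}

Let $s_1\ge s_2\ge s_3\ge s_4\ge0$ be the singular values of $df$. At each point choose orthonormal frames with $df(e_i)=s_i\epsilon_i$. Put $e=\sum s_i^2$, let $J=\pm s_1s_2s_3s_4$ be the Jacobian, and let $J_-=\max\{-J,0\}$. On an Einstein $4$-manifold, orthogonal planes have the same sectional curvature. So we can write
\[
k_1=-K(\epsilon_1,\epsilon_2)=-K(\epsilon_3,\epsilon_4),\quad k_2=-K(\epsilon_1,\epsilon_3)=-K(\epsilon_2,\epsilon_4),
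\]
\[
k_3=-K(\epsilon_1,\epsilon_4)=-K(\epsilon_2,\epsilon_3),
\]
and $k_1+k_2+k_3=3$. Define
\[
D_1=s_1s_2-s_3s_4,\qquad D_2=s_1s_3-s_2s_4,\qquad D_3=s_1s_4-s_2s_3,
\]
so that $D_1\ge D_2\ge|D_3|$, and put
\[
\Psi=6|J|+6-3e+2\sum_{\alpha=1}^3k_\alpha D_\alpha^2.
\]

\begin{prop}\label{prop:identity}
We have
\begin{equation}\label{eq:identity}
6\big(\V(g)-\V(g_0)\big)=\int_M\big(|\nabla df|^2+\Psi+12J_-\big).
\end{equation}
In particular, if $\V(g)=\V(g_0)$ and $\Psi\ge0$ almost everywhere, then $f$ is an isometry.
\end{prop}

\begin{proof}
The Bochner formula for harmonic maps reads
\begin{align*}
\tfrac12\Delta e&=|\nabla df|^2-3e-\sum_{i\ne j}K(\epsilon_i,\epsilon_j)s_i^2s_j^2\\
&=|\nabla df|^2-3e+12|J|+2\sum k_\alpha D_\alpha^2.
\end{align*}
The level set $\{x=\varepsilon\}$ has area $O(\varepsilon^{-3})$, and $\nabla e=O(x^{7/2})$. So the integral of the right hand side is zero.

By Lemma \ref{lem:exist}, $J-1=O(x^{7/2})$ is integrable. Apply Stokes' theorem to the geodesic homotopy from $f_0$ to $f$. It shows that $\int_{\{x\ge\varepsilon\}}J$ differs from $\mathrm{Vol}_{g_0}\{x\ge\varepsilon\}$ by $O(\varepsilon^{1/2})$. Hence $\int_M(1-J)=\V(g)-\V(g_0)$. Adding six times this identity to the previous one gives \eqref{eq:identity}.

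In the last statement, \eqref{eq:identity} forces $\nabla df=0$. Then $f^*g_0-g$ is parallel and tends to zero at infinity. So $f$ is a local isometry, hence a covering map, and $M_0$ is simply connected.
\end{proof}

Call a function $\zeta\ge0$ on the chamber $\{s_1\ge\dots\ge s_4\ge0\}$ \emph{admissible} if it is continuous, if the chamber is covered by finitely many closed sets on each of which $\zeta$ is a polynomial, and if $\zeta$ vanishes to second order at $(1,1,1,1)$. On each of these sets, let $\zeta_i$ be the partial derivatives of the polynomial, and put
\[
G=3\zeta-\frac18\sum_i\zeta_i^2-\frac1{16}\max_i\zeta_i^2.
\]
We also write $\zeta$ for the Lipschitz function $\zeta(s_1,\dots,s_4)$ on $M$. By Lemma \ref{lem:exist} it satisfies $\zeta+|\nabla\zeta|=O(x^6)$.

\begin{lem}\label{lem:kato}
If $\zeta$ is admissible, then $|\nabla df|^2\ge|\nabla\zeta|-3\zeta+G$ almost everywhere.
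\end{lem}

\begin{proof}
The symmetric tensors $T^i=\langle\nabla df,\epsilon_i\rangle$ are trace-free, because $f$ is harmonic. At almost every point the $s_i$ are differentiable, $\nabla s_i=\nabla s_j$ whenever $s_i=s_j$, and $\nabla s_i=0$ whenever $s_i=0$. At such a point, first order perturbation theory gives $\nabla_\eta s_i=T^i(e_i,\eta)$ for each unit vector $\eta=\sum\eta_ie_i$. The trace-free symmetric part of $e_i\otimes\eta$ has squared norm $\frac12+\frac14\eta_i^2$. Therefore, almost everywhere,
\[
\nabla_\eta\zeta=\sum_i\zeta_iT^i(e_i,\eta)\le\sum_i|T^i|^2+\sum_i\zeta_i^2\Big(\frac18+\frac{\eta_i^2}{16}\Big)\le|\nabla df|^2+3\zeta-G.\qedhere
\]
\end{proof}

\section{Fillings with Sectional Curvature at Most $-\frac12$}\label{sec:half}

In view of Lemma \ref{lem:cheeger} and Lemma \ref{lem:kato}, we look for an admissible function with $\Psi+G\ge0$.

\begin{lem}\label{lem:alg1}
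Put $a=s_1$, $b=\frac13(s_2+s_3+s_4)$ and $\delta^2=\sum_{j\ge2}(s_j-b)^2$ with $\delta\ge0$. Let
\[
\zeta=2u^2+4uy+2\delta^2,\qquad u=(a-1)_+,\quad y=(1-b^2)_+.
\]
If $k_1,k_2,k_3\ge\frac12$, then $\Psi+G\ge0$.
\end{lem}

\begin{proof}
Since $\sum D_\alpha^2=\sum_{i<j}s_i^2s_j^2-6|J|$, the hypothesis gives
\begin{equation}\label{eq:e2}
\Psi\ge\sum_{i<j}s_i^2s_j^2-3e+6=\sum_{i<j}(1-s_i^2)(1-s_j^2).
\end{equation}
We have $\sum_{j\ge2}s_j^2=3b^2+\delta^2$. By the Cauchy--Schwarz inequality,
\[
\sum_{2\le i<j}s_i^2s_j^2\ge\frac13\Big(\sum_{2\le i<j}s_is_j\Big)^2=\frac13\Big(3b^2-\frac{\delta^2}2\Big)^2\ge3b^4-b^2\delta^2.
\]
As $a\ge b$, we obtain
\begin{equation}\label{eq:Psiab}
\Psi\ge3(b^2-1)(a^2+b^2-2)-3\delta^2.
\end{equation}

Suppose first that $b\ge1$ or $a\le1$. Then the first term in \eqref{eq:Psiab} is non-negative, and $\zeta=2u^2+2\delta^2$. Since $\sum\zeta_i^2=16(u^2+\delta^2)$, we get $G\ge3u^2+3\delta^2$, and the claim follows.

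Now let $a\ge1\ge b$. Then $\zeta_1=4(u+y)$, and $\zeta_j=-\frac83ub+4(s_j-b)$ for $j\ge2$. Therefore
\[
3\zeta-\frac3{16}\zeta_1^2-\frac18\sum_{j\ge2}\zeta_j^2=3u^2+6uy-3y^2-\frac83u^2b^2+4\delta^2.
\]
Inequality \eqref{eq:Psiab} says that $\Psi\ge-3y(u^2+2u-y)-3\delta^2$. Adding the two and using $1-y=b^2$, we find
\[
\Psi+G\ge\frac13u^2b^2+\delta^2-\frac1{16}\Big(\max_i\zeta_i^2-\zeta_1^2\Big).
\]
For $j\ge2$ we have $|s_j-b|\le\sqrt{2/3}\,\delta$, so
\[
\frac{\zeta_j^2}{16}\le\Big(\frac23ub+\sqrt{\frac23}\,\delta\Big)^2\le\frac43u^2b^2+\delta^2.
\]
On the other hand $\zeta_1^2/16\ge u^2b^2$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Choose a representative $\hat g$ with $R_{\hat g}\ge0$, and take $\zeta$ as in Lemma \ref{lem:alg1}. By Proposition \ref{prop:identity}, Lemma \ref{lem:kato} and Lemma \ref{lem:cheeger},
\[
6\big(\V(g)-\V(g_0)\big)\ge\int_M\big(|\nabla\zeta|-3\zeta\big)\ge0.
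\]
If $\V(g)=\V(g_0)$, then $\zeta\equiv0$ on $M$. Hence $G\le0$ and $\Psi\ge-G\ge0$, so $f$ is an isometry by Proposition \ref{prop:identity}. If $g_0$ has $W^-=0$ and $M=B^4$, then the left hand side of \eqref{eq:top} vanishes. So $\V(g)\le\V(g_0)$, and we are in the case of equality.
\end{proof}

\section{An Isoperimetric Inequality}\label{sec:iso}

We denote the volume and the perimeter of a set $\Omega$ by $|\Omega|$ and $P(\Omega)$. In this section $(M,g)$ is a conformally compact Einstein $4$-manifold, and $\theta>0$ is a constant such that
\begin{equation}\label{eq:yam}
\int_{\partial M}\big(8|d\varphi|_{\hat g}^2+R_{\hat g}\varphi^2\big)\ge6(2\pi^2\theta)^{2/3}\Big(\int_{\partial M}\varphi^6\Big)^{1/3}\qquad\text{for all }\varphi\in H^1(\partial M).
\end{equation}
The round sphere corresponds to $\theta=1$. The next lemma adapts to hypersurfaces the estimate for geodesic spheres in \cite{DJ,LQS}. We pass to the boundary with the distributional Laplacian comparison, as is done in \cite{MWYZ}.

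\begin{lem}\label{lem:HK}
Let $\Omega\subset M$ be a non-empty compact region with $C^{1,1}$ boundary. Suppose that the mean curvature of $\partial\Omega$ satisfies $H\le3\coth\rho_0$ almost everywhere, for some $\rho_0>0$. Then $P(\Omega)\ge2\pi^2\theta\sinh^3\rho_0$.
\end{lem}

\begin{proof}
Let $\rho=\rho_0+d(\cdot,\Omega)$. The normal exponential map of $\partial\Omega$ is Lipschitz, and the usual comparison along normal geodesics \cite{HK} gives
\begin{equation}\label{eq:HK}
\Delta\rho\le3\coth\rho\ \text{ weakly on }M\setminus\Omega,\qquad|\{\rho_0<\rho\le L\}|\le\frac{P(\Omega)}{\sinh^3\rho_0}\int_{\rho_0}^L\sinh^3.
\end{equation}
On a small collar put $r=-\log x$ and $\psi=\rho-r$. The function $\psi$ is bounded, by the triangle inequality. By \eqref{eq:FG},
\[
\nabla^2r=(1+O(x^2))(g-dr^2),\qquad\Delta r=3+\tfrac14R_{\hat g}x^2+O(x^3).
\]
Follow a minimizing geodesic from $\Omega$ after its last entry into the collar. Along it $\dot r\ge0$ and $\ddot r=(1+O(e^{-2\rho}))(1-\dot r^2)$. Integration gives $\operatorname{artanh}\dot r\ge r-C$, that is, $1-\dot r\le Cx^2$. Since $|\nabla\rho|=1$, we have almost everywhere
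\begin{equation}\label{eq:psi}
|\nabla\psi|^2=-2\partial_r\psi=2(1-\dot r)\le Cx^2.
\end{equation}
So the functions $\psi(r,\cdot)$ are uniformly Lipschitz on $(\partial M,\hat g)$. As $r\to\infty$ they converge uniformly to a Lipschitz function $\psi_\infty$.

By \eqref{eq:HK}, $\Delta\psi\le x^2(6e^{-2\psi}-\frac14R_{\hat g}+O(x))$ weakly. Fix a non-zero function $\beta\ge0$ in $C_c^\infty(1,2)$, and test this inequality with $\beta(r/S)e^{-\psi-r}$. Using \eqref{eq:psi} we get
\[
\frac12\int_M\Big(\beta+\frac{\beta'}S\Big)e^{-\psi-r}|\nabla\psi|^2\le\int_M\beta\,e^{-\psi-3r}\Big(6e^{-2\psi}-\frac{R_{\hat g}}4+O(x)\Big).
\]
The volume form is $(1+O(x^2))e^{3r}dr\,dV_{\hat g}$. Divide by $S$ and let $S\to\infty$. The term with $\beta'$ disappears by \eqref{eq:psi}. By weak lower semicontinuity of the Dirichlet integral, $\varphi=e^{-\psi_\infty/2}$ satisfies
\[
\int_{\partial M}\big(8|d\varphi|^2+R_{\hat g}\varphi^2\big)\le24\int_{\partial M}\varphi^6.
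\]
So \eqref{eq:yam} gives $8\int\varphi^6\ge2\pi^2\theta$. On the other hand, $e^{-3L}|\{\rho\le L\}|\to\frac13\int\varphi^6$ as $L\to\infty$. Hence \eqref{eq:HK} gives $8\int\varphi^6\le P(\Omega)/\sinh^3\rho_0$.
\end{proof}

For $\nu\ge0$ define $\varrho(\nu)$ by $\nu=2\pi^2\theta\int_0^{\varrho(\nu)}\sinh^3$.

\begin{prop}\label{prop:iso}
Every bounded set $\Omega\subset M$ of finite perimeter satisfies
\[
P(\Omega)\ge2\pi^2\theta\sinh^3\varrho(|\Omega|)=3\int_0^{|\Omega|}\coth\varrho(\nu)\,d\nu.
\]
\end{prop}

\begin{proof}
We use the method of \cite{Kl}. Fix a smooth connected compact domain $D$ containing $\Omega$ in its interior. For $0<\nu<|D|$ let $I(\nu)$ be the least perimeter in $M$ of a subset of $D$ of volume $\nu$. The function $I$ is positive and continuous, and the infimum is attained. By the regularity theory for this obstacle problem (see \cite{SZ} and \cite[Section 9]{GS}), a minimizer has $C^{1,1}$ boundary. Off $\partial D$ this boundary is smooth with constant mean curvature $H_0$, and $H\le H_0$ almost everywhere on the rest of it. Deforming the part off $\partial D$ shows that the lower left Dini derivative of $I$ at $\nu$ is at least $H_0$.

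Write $I(\nu)=2\pi^2\theta\sinh^3\rho(\nu)$. Then $H_0\ge3\coth\rho(\nu)$, since otherwise Lemma \ref{lem:HK} would apply with some $\rho_0>\rho(\nu)$. It follows that the continuous function $2\pi^2\theta\int_0^{\rho(\nu)}\sinh^3$ has lower left Dini derivative at least $1$. It is therefore at least $\nu$, which means $\rho(\nu)\ge\varrho(\nu)$.
\end{proof}

\section{Non-positively Curved Fillings with Left Invariant Conformal Infinity}\label{sec:npc}

We use the following facts from \cite[Section 3]{Li1}. Let $g$ be a non-positively curved conformally compact Einstein metric on the ball. Then each conformal Killing field of the conformal infinity extends uniquely to a Killing field of $g$. Moreover, the geodesic rays from a point identify its unit tangent sphere homeomorphically with the boundary.

\begin{proof}[Proof of Theorem \ref{thm:npc}]
By these facts, the left translations of $S^3$ extend to an isometric action of $\mathrm{SU}(2)$ on $(B^4,g)$. By Cartan's theorem the action has a fixed point $p$. The unit sphere of $T_pB^4$ is equivariantly homeomorphic to $S^3$. So $\mathrm{SU}(2)$ acts on $T_pB^4$ as the unit quaternions act on $\mathbb H$ by left multiplication. Orient the ball so that the action is the standard one on the half-spin space $\mathbb S_-$ at $p$, and is trivial on $\mathbb S_+$. The induced orientation of $S^3$ does not depend on $g$, because equivariant self-maps of $S^3$ are right translations.

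We claim that $W^-\equiv0$. Otherwise, since $g$ is real analytic, there is a least $m\ge0$ with $\nabla^mW^-(p)\neq0$. This tensor is symmetric in its $m$ derivative indices. The Bianchi identity $\delta W^-=0$ then says that it is symmetric in all of its $m+4$ indices in $\mathbb S_-$. So it lies in $\mathrm{Sym}^{m+4}\mathbb S_-\otimes\mathbb S_+^{\otimes m}$. This space has no non-zero $\mathrm{SU}(2)$-invariant vector, which is a contradiction.

When $W^-=0$, the coefficient $g^{(3)}$ in \eqref{eq:FG} is a fixed multiple of the Cotton--York tensor of $\hat g$; see \cite{LeB1} and \cite[Chapter 5]{FG}. Thus any two metrics as in the theorem have the same $\hat g$ and the same $g^{(3)}$. By Biquard's unique continuation theorem \cite{Bi}, they are isometric near infinity. They are complete, simply connected and real analytic, so they are isometric.

Pedersen's metric has the same symmetry for every $t>0$, so the argument applies to it as well. Hence a non-positively curved filling of $[\hat g_t]$ is isometric to $g_t^P$. By \eqref{eq:PK}, this metric is non-positively curved exactly when $t\ge\frac12$.
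\end{proof}

\section{Uniqueness of Pedersen's Metric}\label{sec:final}

For $\frac12\le t<\frac23$, Pedersen's metric fails to satisfy $K\le-\frac12$ near its center. We now choose a different admissible function. It leaves an error term, but the error vanishes where $df$ is singular. This will allow us to estimate it by an integral over the model.

\begin{lem}\label{lem:alg2}
Put $a=s_1$, $c=s_2$, $b=\frac12(s_3+s_4)$ and $\delta=\frac12(s_3-s_4)$. Let
\[
u=a-1,\quad v=c-1,\quad y=(1-b^2)_+,\quad\zeta=\Big(2(u+y)^2+2\big(v+\tfrac y2\big)^2-y^2\Big)_+.
\]
Suppose that $k_\alpha=1+\frac12w-\frac32wn_\alpha^2$, where $0\le w\le1$ and $\sum n_\alpha^2=1$. Then
\[
\Psi+G\ge-w\,\mathcal E,\qquad\mathcal E=\min\big\{6|J|,\ \tfrac32\zeta,\ \tfrac94|J|\zeta\big\}.
\]
\end{lem}

\begin{proof}
Since $D_1^2$ is the largest of the $D_\alpha^2$, we have $\Psi\ge(1-w)\Psi_0+w\Psi_1$, where
\begin{align*}
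\Psi_0&=6|J|+6-3e+2(D_1^2+D_2^2+D_3^2),\\
\Psi_1&=6|J|+6-3e+3(D_2^2+D_3^2).
\end{align*}
So it is enough to prove that $\Psi_0+G\ge0$ and $\Psi_1+G\ge-\mathcal E$. We have
\[
|J|=ac(b^2-\delta^2),\quad D_1\ge ac-b^2\ge0,\quad D_2^2+D_3^2=2b^2(a-c)^2+2\delta^2(a+c)^2.
\]
Put $\Theta=6(ac-1)(b^2-1)+(6b^2-3)(a-c)^2$. Substituting and using $a^2+c^2\ge2ac$, we get
\begin{align}
\Psi_0&\ge\Theta+2(ac-b^2)^2-2b^2(a-c)^2+(10ac-6)\delta^2,\label{eq:P0}\\
\Psi_1&\ge\Theta+(18ac-6)\delta^2.\label{eq:P1}
\end{align}

If $b\ge1$, then $\Psi_0,\Psi_1\ge0$ by these inequalities. In this case $\zeta=2u^2+2v^2$, so $G\ge0$ as well.

Next suppose that $b\le1$ and that the polynomial defining $\zeta$ is non-positive. Then $G=0$ and $u\le0$, so all $s_i\le1$. Hence $\Psi_0\ge0$, as in \eqref{eq:e2}. Also $4|J|\le(s_1^2+s_2^2)(s_3^2+s_4^2)$, and so
\begin{align*}
\Psi_1&=3(s_1^2+s_2^2)(s_3^2+s_4^2)-6|J|-3e+6\\
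&\ge\tfrac32(2-s_1^2-s_2^2)(2-s_3^2-s_4^2)\ge0.
\end{align*}

From now on $b^2=1-y$, and the polynomial defining $\zeta$ is non-negative.

\smallskip
\emph{Step 1: reduction to a piecewise quadratic form.} We have $u\ge v\ge b-1\ge-y$. We claim that $u+y\ge|v+\frac y2|$ and $u\ge-\frac y2$. This is clear if $v\ge-\frac y2$. Otherwise $|v+\frac y2|\le\frac y2$, and the sign of the polynomial gives $u+y\ge\frac y2$. The partial derivatives of $\zeta$ are
\[
\zeta_1=4(u+y),\qquad\zeta_2=4v+2y,\qquad\zeta_3=\zeta_4=-bZ,\qquad Z=4u+2v+3y.
\]
Thus $|\zeta_2|\le\zeta_1$ and $Z+\zeta_1=8u+2v+7y\ge0$. It follows that $\max\zeta_i^2\le\zeta_1^2+16b^2\Gamma$, where
\[
\Gamma=\tfrac1{16}(2v-y)_+(8u+2v+7y).
\]
Therefore
\begin{align*}
G&\ge3u^2+6uy+(2v+y)^2-\tfrac14b^2Z^2-b^2\Gamma,\\
\Theta&=-6y(u+v)-3u^2-3v^2+6b^2(u^2-uv+v^2).
\end{align*}
Adding these and using $1=y+b^2$, we obtain $\Theta+G\ge y(y-v)^2+b^2Q$, where
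\[
Q=2u^2+6v^2-10uv-6uy-5vy-\tfrac54y^2-\Gamma.
\]

We claim that $y(y-v)^2+(10ac-6)\delta^2\ge0$. We may assume that $ac<\frac35$, so that $c^2<\frac35$. We have $\delta\le\frac c2$, $y\ge1-c^2$ and $-v\ge\frac12(1-c^2)$. So it suffices to check that
\[
9(1-c^2)^3\ge c^2(6-10c^2).
\]
For $c^2\le\frac12$ the left side is at least $\frac98$ and the right side is at most $\frac9{10}$. For $\frac12\le c^2\le\frac35$ the left side is at least $\frac{72}{125}$ and the right side is at most $\frac12$. This proves the claim. Now \eqref{eq:P0} and \eqref{eq:P1} give
\begin{align}
\Psi_0+G&\ge b^2\big(Q-2(u-v)^2\big)+2(ac-b^2)^2,\label{eq:Q0}\\
\Psi_1+G&\ge b^2Q+8ac\,\delta^2.\label{eq:Q1}
\end{align}

We record two estimates. If $\Gamma\ne0$, then $u\ge v\ge\frac y2\ge0$ and
\begin{equation}\label{eq:Gam}
\Gamma=uv+\tfrac14v^2+\tfrac34vy-\tfrac12uy-\tfrac7{16}y^2\le uv+\tfrac14v^2+\tfrac14vy.
\end{equation}
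If $u\le0$, then $\Gamma=0$ and $|u|\le|v|\le y$. In this case $2u^2+6v^2\ge8uv$ and $uv\le|u|y$, so
\begin{equation}\label{eq:neg}
Q\ge\big(4|u|+5|v|\big)y-\tfrac54y^2.
\end{equation}

\smallskip
\emph{Step 2: $\Psi_0+G\ge0$.} Suppose that $u+v+y<0$. Then $u<0$ and $|u|+|v|>y$. Since $(u-v)^2\le|v|y$, inequality \eqref{eq:neg} gives $Q-2(u-v)^2\ge3y^2-\frac54y^2\ge0$, and we conclude by \eqref{eq:Q0}.

Suppose that $u+v+y\ge0$. Since $(a-b)(c-b)\ge0$ and $2(1-b)\ge y$, we have
\[
ac-b^2\ge b(a+c-2b)\ge b(u+v+y).
\]
So the right hand side of \eqref{eq:Q0} is at least $b^2$ times
\[
2u^2+6v^2-2uv-2uy-vy+\tfrac34y^2-\Gamma.
\]
If $\Gamma=0$, this equals $2(u-\frac{v+y}2)^2+\frac32v^2+(2v-\frac y2)^2$. If $\Gamma\ne0$, it equals
\[
(u-\tfrac32v)^2+(u-\tfrac34y)^2+\tfrac74v(2v-y)+\tfrac58y^2.
\]
Both expressions are non-negative.

\smallskip
\emph{Step 3: $\Psi_1+G\ge-\mathcal E$.} First,
\begin{equation}\label{eq:Qz}
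Q+\tfrac32\zeta=5(u-v)^2+3v^2+(v-y)^2-\Gamma\ge0.
\end{equation}
Indeed, if $\Gamma\neq0$, then \eqref{eq:Gam} gives $\Gamma\le v(u-v)+\frac74v^2$. Next we claim that
\begin{equation}\label{eq:alt}
\text{either }Q\ge0,\quad\text{or else}\quad ac\ge\tfrac23\ \text{ and }\ {-Q}\le6ac.
\end{equation}
There are three cases.
\begin{itemize}
\item Let $v\ge0$. Then $ac\ge1$. By \eqref{eq:Gam} and $y\le1$,
\[
-Q\le11uv-2u^2-\tfrac{23}4v^2+6u+6v+\tfrac54\le6(1+u)(1+v).
\]
\item Let $v\le0\le u$. If $|v|\ge\frac13$, then $|v|\ge\frac y3$ and $Q\ge2u^2-\frac83uy+\frac{13}{12}y^2\ge0$. Otherwise $ac\ge c\ge\frac23$ and $-Q\le6uc+\frac54\le6ac$.
\item Let $u\le0$. If $|u|+|v|\ge\frac13$, then $Q\ge(\frac43-\frac54y)y\ge0$ by \eqref{eq:neg}. Otherwise $ac\ge\frac23$ and $-Q\le\frac54\le6ac$.
\end{itemize}
This proves \eqref{eq:alt}. If $Q\ge0$, we are done by \eqref{eq:Q1}. If $Q<0$, then \eqref{eq:Q1} and \eqref{eq:alt} give
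\[
\Psi_1+G\ge-(b^2-\delta^2)|Q|=-\frac{|J|\,|Q|}{ac}.
\]
By \eqref{eq:alt}, \eqref{eq:Qz} and $b\le1$, the quantity $(b^2-\delta^2)|Q|$ is at most each of $6|J|$, $\frac32\zeta$ and $\frac94|J|\zeta$.
\end{proof}

\begin{prop}\label{prop:low}
Let $\frac12\le t\le\frac23$, and let $(M,g)$ be an oriented filling of $[\hat g_t]$. Then $\V(g)\ge\V(g_t^P)$, with equality only if $g$ is isometric to $g_t^P$.
\end{prop}

\begin{proof}
We apply Section \ref{sec:harm} with $g_0=g_t^P$. The normalized self-dual parts of $\epsilon_1\wedge\epsilon_2$, $\epsilon_1\wedge\epsilon_3$ and $\epsilon_1\wedge\epsilon_4$ form an orthonormal basis of $\Lambda^+$. So by \eqref{eq:PK}, Lemma \ref{lem:alg2} applies at each point of $M$, with $w\circ f\in(0,1]$ in place of $w$. Together with Proposition \ref{prop:identity} and Lemma \ref{lem:kato}, it gives
\begin{equation}\label{eq:pre}
6\big(\V(g)-\V(g_0)\big)\ge\int_M\big(|\nabla\zeta|-3\zeta-(w\circ f)\,\mathcal E+12J_-\big).
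\end{equation}

The map $f$ is proper and has degree one. So we can choose a measurable set $E\subset\{J>0\}$ which contains exactly one preimage of almost every point of $M_0$, and on which $f$ is injective. The remaining preimages of a regular value have positive and negative Jacobian in equal numbers. By the area formula, $\int_{M\setminus E}|J|=2\int_MJ_-$. As $\mathcal E\le6|J|$, the integral of $(w\circ f)\,\mathcal E$ over $M\setminus E$ is at most $12\int_MJ_-$. On $E$ we have $(w\circ f)\,\mathcal E\le\phi\zeta$, where
\[
\phi=\tfrac94(w\circ f)\min\{J,\tfrac23\}\,\mathbf 1_E.
\]
Put $\Omega_\lambda=\{\zeta>\lambda\}$, which is bounded for $\lambda>0$. By the coarea formula, \eqref{eq:pre} implies
\begin{equation}\label{eq:coarea}
6\big(\V(g)-\V(g_0)\big)\ge\int_0^\infty\Big(P(\Omega_\lambda)-3|\Omega_\lambda|-\int_{\Omega_\lambda}\phi\Big)d\lambda.
\end{equation}

We claim that every bounded set $\Omega$ of finite perimeter and positive volume satisfies
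\begin{equation}\label{eq:claim}
\int_\Omega\phi<P(\Omega)-3|\Omega|.
\end{equation}
Let $w^*(\nu)$ be the value of $w$ on the boundary of the centered ball of volume $\nu$ in $M_0$. The push-forward by $f$ of the measure $\min\{J,\frac23\}\mathbf 1_{E\cap\Omega}\,dV_g$ is at most $dV_{g_0}$, and its mass is at most $\frac23|\Omega|$. Since $w^*$ is decreasing,
\[
\int_\Omega\phi\le\frac94\int_0^{\frac23|\Omega|}w^*(\nu)\,d\nu=\frac32\int_0^{|\Omega|}w^*\big(\tfrac23\nu\big)\,d\nu.
\]
For $t\le1$ we have $\hat g_t\le\hat g_1$, $R_{\hat g_t}\ge6$ and $dV_{\hat g_t}=\sqrt t\,dV_{\hat g_1}$. So the Sobolev inequality of the round sphere gives \eqref{eq:yam} with $\theta=\sqrt t$. By Proposition \ref{prop:iso}, the claim follows once we show that
\begin{equation}\label{eq:point}
w^*\big(\tfrac23\nu\big)<2(\coth\varrho-1),\qquad\varrho=\varrho(\nu),\quad\nu>0.
\end{equation}

Put $\xi=\sinh^2(\varrho/2)$, so that $\nu=16\pi^2\sqrt t\,N(\xi)$. By \eqref{eq:Pvol}, the centered ball of volume $\frac23\nu$ in $M_0$ is $\{z\le1+\xi'\}$, where
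\[
N(\xi')=\tfrac23t^{-3/2}N(\xi)\ge\sqrt{\tfrac32}\,N(\xi)\ge\big(\tfrac{16}{15}\big)^3N(\xi)\ge N\big(\tfrac{16}{15}\xi\big).
\]
Thus $\xi'\ge\frac{16}{15}\xi$. Since $t\ge\frac12$, it follows that
\[
\frac1{w^*(\frac23\nu)}\ge\big(1+\tfrac{16}{15}\xi\big)^3\ge1+\tfrac{16}5\xi+\tfrac{17}5\xi^2+\xi^3.
\]
On the other hand,
\[
\frac1{2(\coth\varrho-1)}=\tfrac12e^\varrho\sinh\varrho\le\sinh^2\varrho+\tfrac14=4\xi^2+4\xi+\tfrac14.
\]
The difference of the two polynomials is $(\xi-\frac45)^2(\xi+1)+\frac4{25}\xi+\frac{11}{100}>0$. This proves \eqref{eq:point}, and hence \eqref{eq:claim}.

By \eqref{eq:coarea} and \eqref{eq:claim}, $\V(g)\ge\V(g_0)$, and equality forces $\zeta\equiv0$ on $M$. In that case $\mathcal E=0$ and $G\le0$, so Lemma \ref{lem:alg2} gives $\Psi\ge0$. Then $f$ is an isometry by Proposition \ref{prop:identity}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
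For $\frac23\le t\le4$, the metric $g_t^P$ has $K\le-\frac12$ and $R_{\hat g_t}=8-2t\ge0$, so Theorem \ref{thm:general} applies. For $\frac12\le t\le\frac23$ we use Proposition \ref{prop:low}. In both cases
\[
\V(g)\ge\V(g_t^P)=\frac{4\pi^2}3\,t(2-t),
\]
with equality only if $g$ is isometric to $g_t^P$. By \eqref{eq:top} it follows that $2\chi(M)-3\tau(M)\ge2$, and that equality here forces $\V(g)=\V(g_t^P)$. For $M=B^4$ we have $\chi=1$ and $\tau=0$. So equality holds, and $g$ is Pedersen's metric.
\end{proof}

\end{document}
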